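# The Stable Topology of Gorenstein Curves and Their Differentials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal M_g$ be the moduli stack of smooth complex projective curves of genus $g\ge2$, and let $\mathbb E_m$, $m\ge1$, be the vector bundle with fibres $H^0(C,\omega_C^m)$. Mumford [Mu2] showed that for each $j\ge1$ the Chern characters $\mathrm{ch}_j(\mathbb E_m)$ are multiples of a single class $\kappa_j$. He conjectured that the $\kappa_j$ freely generate the rational cohomology in a range that grows with $g$. Harer [Har] proved that the homology in a given degree is eventually independent of $g$. Madsen and Weiss [MW] identified the limit with the homology of an infinite loop space, and so proved the conjecture. Both proofs rest on the topology of smooth surfaces.

The dualizing sheaf $\omega_C$ remains a line bundle on a much larger class of curves, the Gorenstein ones. The stack of Gorenstein curves with $\omega_C$ ample, and its open substack $\mathcal G_g$ of reduced curves, have been put forward as natural places in which to look for compactifications of $\mathcal M_g$ [AHL, GMP]. For large $g$ they have components whose general curve cannot be smoothed, so the topology of surfaces is not available. The closest earlier result on their topology that we know is due to Bozlee [Bo1, Bo2], who proved that the stack of *all* reduced connected curves of genus $g$ is connected. This does not pass to the open substack $\mathcal G_g$, since the curves that join the components need not be Gorenstein.

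**Question:** Is $\mathcal G_g$ connected? Do the theorems of Harer and Madsen–Weiss have counterparts for Gorenstein curves with arbitrary singularities?

We answer the first question, and we answer the second for curves equipped with a differential. Let $\mathcal P_g$ be the stack of pairs $(C,\eta)$, where $C$ is a Gorenstein curve of genus $g$ with $\omega_C$ ample, possibly reducible or non-reduced, and $\eta\in H^0(C,\omega_C)$ vanishes identically on no component. Over smooth curves the choice of $\eta$ is a choice of a point in $\mathbb C^g-\{0\}$, so it does not affect stable homology. Write $ko$ for connective real K-theory, and set
$$Y=\Omega^\infty(ko\wedge\mathbb{CP}^\infty).$$

**Theorem A:** [Stable Homotopy Type] *For $g\ge3$ there is a $(g-1)$-connected map*
$$\mathcal P_g\longrightarrow BU\times Y,$$
*whose first component classifies $\mathbb E_1$. In particular, $H_i(\mathcal P_g;\mathbb Z)$ is independent of $g$ for $i\le g-2$, and for $1\le i\le g-2$,*
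$$\pi_i(\mathcal P_g)\cong\begin{cases}\mathbb Z^{\lfloor (j+3)/2\rfloor}& i=2j,\\ 0& i\text{ odd}.\end{cases}$$

Unlike Harer's theorem, this holds for homotopy groups as well as for homology. The counterpart of Mumford's conjecture is:

**Theorem B:** [Stable Cohomology] *For $g\ge3$, in degrees at most $g-2$, the ring $H^*(\mathcal P_g;\mathbb Q)$ is the polynomial ring on the classes*
$$\mathrm{ch}_j(\mathbb E_m),\qquad j\ge1,\quad 1\le m\le\lfloor (j+3)/2\rfloor .$$

For curves without a differential we prove the following. Here $\mathcal B_g$ is the stack of Gorenstein curves of genus $g$, not necessarily reduced, with $\omega_C$ ample and globally generated.

**Theorem C:** [Connectivity] *(i) For every $g\ge2$, the stack $\mathcal G_g$ is connected and simply connected.*

*(ii) For $g\ge5$, the stack $\mathcal B_g$ is connected, and its integral homology in degrees $1,2,3$ is $0,\mathbb Z^2,0$.*

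We do not determine the higher homology of $\mathcal G_g$ or $\mathcal B_g$, and we do not know whether the range in Theorem A is sharp.

The proofs replace a curve by the zeros of its differential. Up to homotopy, $(C,\eta)$ is determined by the finite scheme $\{\eta=0\}$, a square root of its dualizing sheaf, and a Lagrangian subspace. Finite schemes can be added, and their stable topology is that of a space of labelled particles.

Several ingredients are borrowed. Degenerating a curve to a cone is Pinkham's construction [Pi]; Chen and Yu [CY] use it to attach Gorenstein singularities to differentials on smooth curves. The Lagrangian subspace expresses the classical self-association of a canonical divisor [EP]. The relation between finite Gorenstein algebras and hermitian K-theory is due to Hoyois, Jelisiejew, Nardin and Yakerson [HJNY]. Proposition 4.6 is a case of the local-to-global principle of Kupers and Miller [KM], which we prove with vanishing lines in the manner of [GKR].

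Section 3 makes the reduction to finite schemes, and Section 4 stabilizes them. Theorems A and B are proved in Section 5, and Theorem C in Section 6.

## §2. Stacks of Gorenstein Curves

*(i) Definitions*

We work over $\mathbb C$. Families are taken over $\operatorname{Spec}k$, with $k$ a finitely generated $\mathbb C$-algebra.

**Definition 2.1:** *A* Gorenstein curve *is a projective Gorenstein scheme $C$ of pure dimension one with $H^0(C,\mathcal O_C)=\mathbb C$. Its genus is $h^1(\mathcal O_C)$. A section of $\omega_C$ is* regular *if it is not a zero divisor, or equivalently if it vanishes identically on no component of $C_{\rm red}$.*

The stack of all proper curves is algebraic and locally of finite type [SP]. The Gorenstein curves of genus $g$ with $\omega_C$ ample form an open substack of it, in which $\mathcal G_g$ and $\mathcal B_g$ are open. The stack $\mathcal P_g$ is the open substack of regular sections in the total space of $\mathbb E_1$.

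*(ii) Homotopy types*

The homotopy type of a stack is the realization of the Čech nerve of an atlas, taken in the analytic topology [No]. We use these standard properties.

- It can be computed from the Čech nerve of any smooth surjection.
- For a quotient stack it is the Borel construction.
- It preserves finite products, so a morphism $\mathbb A^1\times\mathcal X\to\mathcal X'$ gives a homotopy.
- A stack of finite type has finitely generated homology groups.

A map is *$r$-connected* if it is bijective on $\pi_i$ for $i<r$ and onto for $i=r$. Many of the maps below are smooth but are not fibrations, and for them we have two lemmas.

**Lemma 2.2:** *A smooth surjection with connected fibres is bijective on $\pi_0$ and onto on $\pi_1$.*

**Proof:** The map is open with connected fibres. So every connected covering of a component of the target has connected pull-back. ∎

**Lemma 2.3:** *Let $p:\mathcal E\to\mathcal X$ be smooth and quasi-projective, and let $\mathcal E'\subset\mathcal E$ be locally closed and smooth over $\mathcal X$. Let $\Lambda$ be a local system of infinite cyclic groups on $\mathcal E$. If $H_i(\mathcal E_x,\mathcal E'_x;\Lambda)=0$ for all $i\le r$ and all $x\in\mathcal X(\mathbb C)$, then $H_i(\mathcal E,\mathcal E';\Lambda)=0$ for $i\le r$.*

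**Proof:** The conclusion is preserved by homotopy colimits, so we may take $\mathcal X$ to be an affine scheme. If $p$ has relative dimension $d$, Verdier duality shows that $p^*$ has the left adjoint $p_\sharp=Rp_![2d]$, which commutes with base change. The stalk of $p_\sharp\Lambda$ at $x$ therefore computes $H_*(\mathcal E_x;\Lambda)$. The same holds for $p'=p|_{\mathcal E'}$.

By hypothesis, the cone $K$ of $p'_\sharp\Lambda\to p_\sharp\Lambda$ lies in cohomological degrees $<-r$. Hence $R\mathrm{Hom}(K,\mathbb Q/\mathbb Z)$ lies in degrees $>r$. By adjunction, its $i$-th cohomology group is $\mathrm{Hom}(H_i(\mathcal E,\mathcal E';\Lambda),\mathbb Q/\mathbb Z)$. ∎

## §3. The Description by Zeros

*(i) Spin algebras*

**Definition 3.1:** *A* spin algebra *of rank $n$ over $k$ is a triple $(A,L,q)$. Here $A$ is a commutative $k$-algebra which is projective of rank $n$, $L$ is an invertible $A$-module, and $q:L^2\to k$ is a $k$-linear map such that the symmetric form $q(ab)$ on $L$ is perfect. Powers $L^m$ are tensor powers over $A$.*

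Let $\mathcal S_n$ be the stack of spin algebras of rank $n$. Let $\mathcal L_g$ be the stack of spin algebras of rank $2g-2$ together with a Lagrangian $V\subset L$, that is, an isotropic $k$-subbundle of rank $g-1$. We do not require $V$ to be an $A$-submodule. Both stacks are quotients of schemes of structure constants, and have finite type.

To a point of $\mathcal L_g$ we attach the graded algebra
$$S=k\oplus V\oplus\ker q\oplus L^3\oplus L^4\oplus\cdots\ \subset\ \bigoplus_{m\in\mathbb Z}L^m.\tag{3.2}$$
It is closed under multiplication because $V$ is isotropic.

*(ii) Canonical rings*

**Proposition 3.3:** *Let $g\ge2$. Passing to the canonical ring identifies $\mathcal P_g$ with the stack of the following data: a point of $\mathcal L_g$, a commutative graded $k$-algebra $R=\bigoplus_{m\ge0}R_m$, a non-zero-divisor $\eta\in R_1$, and a graded isomorphism $R/\eta R\cong S$.*

**Proof:** Start with $(C,\eta)$, and let $Z=\operatorname{Spec}A$ be the zero scheme of $\eta$. It is finite and flat of degree $\chi(\omega)-\chi(\mathcal O)=2g-2$. Put $L=\omega|_Z$. We have exact sequences
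$$0\longrightarrow\omega^{m-1}\xrightarrow{\ \eta\ }\omega^m\longrightarrow L^m\longrightarrow0.\tag{3.4}$$
Let $q:L^2\to H^1(\omega)=k$ be the connecting map. By adjunction $L^2$ is the dualizing module of $Z$ and $q$ is its trace, so $(A,L,q)$ is a spin algebra.

On a fibre and for $m\ge2$, multiplication by $\eta^{m-1}$ embeds $H^0(\omega^{1-m})$ in the constants that vanish on $Z$. So this group is zero, and by duality $H^1(\omega^m)=0$. Together with $h^0(\mathcal O)=1$, this shows that each $R_m=H^0(\omega^m)$, $m\ge0$, is projective and commutes with base change.

By (3.4), $R_m/\eta R_{m-1}$ equals $L^m$ for $m\ge3$ and $\ker q$ for $m=2$. For $m=1$ it is a subbundle $V\subset L$ of rank $g-1$. It is isotropic because $V\cdot V$ lies in the image of $R_2$. Thus $R/\eta R=S$.

Conversely, start with the data in the statement, and put $C=\operatorname{Proj}R$. Locally on $\operatorname{Spec}k$ we may choose a generator $\ell$ of $L$. Then $S$ is finite over $k[\ell^3]$, so $R$ is finitely generated. Each $R_m$ is projective, so $C$ is flat and projective over $k$, and $\eta$ is a non-zero-divisor on every fibre.

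If $r_3,r_4\in R$ lift $\ell^3,\ell^4$, then $C$ is covered by the open sets $\eta\ne0$ and $r_3r_4\neq0$. On these, $\eta$ and $r_4/r_3$ respectively are units of degree one. Hence $\mathcal O(1)$ is an ample line bundle and $\mathcal O(m)=\mathcal O(1)^m$. The zero scheme of $\eta$ is $\operatorname{Proj}S=\operatorname{Spec}A$, and $\mathcal O(1)$ restricts to $L$ on it.

Suppose for the moment that $k=\mathbb C$. Since $\ell^3$ is a non-zero-divisor, $S$ is Cohen–Macaulay of dimension one. Its local cohomology at the vertex is $(\bigoplus_{m\in\mathbb Z}L^m)/S$. The form $q$ pairs $L^m$ perfectly with $L^{2-m}$, and (3.2) shows that $S_m^\perp=S_{2-m}$ for every $m$. So the canonical module of $S$, which is the graded dual of the local cohomology, is $S(2)$.

It follows that $R$ is Gorenstein of dimension two, with canonical module $R(1)$. Therefore $R_m=H^0(\mathcal O(m))$ for all $m$, and $C$ is a Gorenstein curve with $\omega_C\cong\mathcal O(1)$. Its genus is $\dim R_1=g$.

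For general $k$, cohomology and base change now give $R_m=H^0(\mathcal O(m))$ and $H^1(\mathcal O(2))=0$. So the connecting map identifies $H^1(\mathcal O(1))$ with $L^2/\ker q$, which $q$ identifies with $k$. By duality, this functional corresponds to a map $\mathcal O(1)\to\omega_{C/k}$. On each fibre the map is non-zero, hence an isomorphism, because $h^0(\mathcal O)=1$. It is the unique isomorphism under which the connecting map becomes $q$. The two constructions are therefore inverse to each other. ∎

*(iii) The retraction*

Let $z:\mathcal P_g\to\mathcal L_g$ be the morphism $(C,\eta)\mapsto(A,L,q,V)$.

**Theorem 3.5:** *The map $z$ is a homotopy equivalence, and so is its restriction over any open substack of $\mathcal L_g$.*

**Proof:** We use Proposition 3.3. The ring $S[y]$, with the element $y$ of degree one, defines a section of $z$. Given $(R,\eta)$ over $k$, consider
$$R'=R[s,y]/(\eta-sy)$$
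over $k[s]$, with $s$ in degree zero. The elements $y,\ \eta-sy$ form a regular sequence of positive degree, so they may be permuted. Thus $y$ is a non-zero-divisor in $R'$, and $R'/yR'=S[s]$.

We obtain a morphism $\mathbb A^1\times\mathcal P_g\to\mathcal P_g$ over $\mathcal L_g$. At $s=1$ it is the identity, and at $s=0$ it is $z$ followed by the section. ∎

**Example 3.6:** Let $n=2g-2$ and suppose that $A$ is reduced. Then $(A,L,q)$ is $\mathbb C^n$ with the standard form, and its automorphisms are the signed permutations. The Lagrangians form the variety $O(n)/U(g-1)$. This has two simply connected components, which are exchanged by any element of determinant $-1$. So this open part of $\mathcal L_g$ is connected, and its fundamental group is the group $\Gamma$ of signed permutations of determinant one.

The curve $\operatorname{Proj}S[y]$ is here a union of $n$ rational curves through one point. These curves depend on $(g-1)(g-2)/2$ parameters, and their automorphism groups have dimension at most $2n$. For large $g$, most of them are therefore not limits of smooth curves; compare [Mu1, Pi].

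## §4. Homology Stabilization of Spin Algebras

*(i) Frobenius algebras*

A *Frobenius algebra* is a pair $(A,\varphi)$ such that $(A,A,\varphi)$ is a spin algebra. Equivalently, it is a spin algebra with a chosen generator of $L$. Let $\mathcal F_n$ be the stack of Frobenius algebras of rank $n$, and let $\mathcal F_n^0$ be the substack where $\varphi(1)=0$. Thus $\mathcal F_0$ is a point and $\mathcal F_1=\mathbb C^*$.

Taking the product with $(\mathbb C,\mathrm{id})$ gives stabilization maps $\sigma:\mathcal F_{n-1}\to\mathcal F_n$ and $\sigma:\mathcal S_{n-1}\to\mathcal S_n$. The symmetric form gives maps $\mathcal F_n\to\mathcal S_n\to BO(n)$. A superscript minus on a coefficient group means the twist by the orientation character of $O(n)$.

The first result is from [HJNY]; we include its short proof.

**Proposition 4.1:** *For $n\ge2$ one has $\mathcal F_n^0\simeq BO(n-2)$, and the resulting map $BO(n-2)\to BO(n)$ is the standard one.*

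**Proof:** A quadratic space $E$ of rank $n-2$ gives the graded algebra $k\oplus E\oplus k$. Its product $E\times E\to k$ is the form, and $\varphi$ is the last projection.

Conversely, given $(A,\varphi)$ with $\varphi(1)=0$, put $E=\ker\varphi/k\cdot1$. The algebra
$$k[s]\cdot1+s(\ker\varphi)[s]+s^2A[s]\ \subset\ A[s],$$
with the functional $s^{-2}\varphi$, is a point of $\mathcal F_n^0$ over $k[s]$. It is $A$ at $s=1$ and $k\oplus E\oplus k$ at $s=0$. ∎

**Proposition 4.2:** *For $n\ge2$ and $\Lambda=\mathbb Z$ or $\mathbb Z^-$, one has $H_i(\mathcal F_n,\mathcal F^0_n;\Lambda)=0$ for $i\le n-2$.*

**Proof:** Over the stack of commutative algebras $A$ of rank $n$, the two stacks are open in the vector bundles $A^*$ and $(A/\mathbb C)^*$. By Lemma 2.3 it suffices to examine the fibres. They are empty unless $A$ is Gorenstein. In that case, let $x_1,\dots,x_r$ span the socles of the local factors of $A$. Then $(A,\varphi)$ is Frobenius exactly when all $\varphi(x_i)$ are non-zero.

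If $A$ is not reduced, then $1,x_1,\dots,x_r$ are linearly independent. The inclusion of fibres is then
$$(\mathbb C^*)^r\times\mathbb C^{n-r-1}\subset(\mathbb C^*)^r\times\mathbb C^{n-r},$$
which is a homotopy equivalence.

If $A$ is reduced, the inclusion of fibres is $\{\sum t_i=0\}\subset(\mathbb C^*)^n$. After splitting off a factor $\mathbb C^*$, this is the natural embedding in $(\mathbb C^*)^{n-1}$ of the complement of $n-1$ general affine hyperplanes in $\mathbb C^{n-2}$. By Hattori's theorem [Hat] it is equivalent to the inclusion of the $(n-2)$-skeleton of the torus, so it is $(n-2)$-connected. ∎

**Corollary 4.3:** *Every $\mathcal F_n$ is connected. Moreover:*

*(i) $H_i(\mathcal F_n)\to H_i(BO)$ is bijective for $i\le n-3$ and onto for $i=n-2$.*

*(ii) $H_i(\mathcal F_n,\mathcal F_{n-1})=0$ for $i<n/2$.*

*(iii) If $\mathbb F$ is a field of characteristic not $2$, then $H_i(\mathcal F_n;\mathbb F^-)=0$ for $i<n/2$.*

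**Proof:** Connectedness and (i) follow from Propositions 4.1 and 4.2, since $BO(n-2)\to BO$ is $(n-2)$-connected. Note that the generating loop of $\mathcal F_1$ reverses orientation.

For $n\le2$, statements (ii) and (iii) concern only $H_0$, and they follow. For $n\ge4$, the inequality $i<n/2$ implies $i\le n-3$, so (ii) follows from (i). For $n=3$, the group $H_1(\mathcal F_3)$ is a quotient of $H_1(BO(1))=\mathbb Z/2$. It is therefore generated by the loop from $\mathcal F_1$, and (ii) holds again.

For $n\ge3$ and $i<n/2$, the group in (iii) is a quotient of $H_i(BO(n-2);\mathbb F^-)$. This vanishes for all $i$ when $n$ is odd, and for $i<n-2$ when $n$ is even. ∎

*(ii) Labelled configurations*

Orthogonal sum makes $\mathcal F=\coprod\mathcal F_n$, $\mathcal S=\coprod\mathcal S_n$ and $\mathcal Q=\coprod BO_n(\mathbb C)$ into $E_\infty$-spaces, graded by rank. We regard the group completion $M^{gp}$ of an $E_\infty$-space $M$ as a connective spectrum, so that $\mathcal Q^{gp}=ko$ [Se1].

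For a space $X$, let $X\otimes M$ be the homotopy colimit, in $E_\infty$-spaces, of the constant diagram $M$ indexed by $X$. If $X$ is the realization of a simplicial finite set $X_\bullet$, then $X\otimes M$ is the realization of $M^{X_\bullet}$. Group completion preserves homotopy colimits, so $(X\otimes M)^{gp}=X_+\wedge M^{gp}$.

**Definition 4.4:** *Let $X\subset\mathbb C^p$ be open. Then $\mathcal F(X)$ is the analytic stack of Frobenius algebras with elements $u_1,\dots,u_p\in A$ whose joint spectrum lies in $X$. Similarly, $\mathcal Q(X)$ is the stack of non-degenerate quadratic spaces with $p$ commuting self-adjoint operators whose joint spectrum lies in $X$.*

A point of either stack is a finite configuration in $X$, labelled by algebras or by quadratic spaces. The second is a version of Segal's model for K-homology [Se2]. For $M=\mathcal F$ or $\mathcal Q$, each $x\in X$ gives an $E_\infty$-map $M\to M(X)$, by taking the $u_i$ to be the scalars $x_i$. These assemble to a map $\alpha_X:X\otimes M\to M(X)$, compatible with the forgetful maps from $\mathcal F$ to $\mathcal Q$.

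**Proposition 4.5:** *The map $\alpha_X$ is a homotopy equivalence.*

**Proof:** If $X$ is convex, contract the $u_i$ linearly to a point of $X$. If $X=X_1\sqcup X_2$, the spectral projections give $M(X)=M(X_1)\times M(X_2)$. So the proposition holds for every member of the poset $\mathcal U$ of finite disjoint unions of convex open subsets of $X$. It remains to show that both sides, as spaces, are the homotopy colimits of their values on $\mathcal U$.

We use [Lu, Theorem A.3.1]: a space is the homotopy colimit of a diagram of open subsets if, for each point, the indices whose subsets contain that point form a weakly contractible category. The members of $\mathcal U$ containing a given finite subset of $X$ form a non-empty poset which is directed downwards, and hence contractible.

The criterion thus applies to the open sets $M_n(U)\subset M_n(X)$, after passing to frame bundles and then taking homotopy orbits under $GL_n$. It also applies to the open sets $U^n\subset X^n$. This proves the claim for $X\otimes N$ when $N$ is the free $E_\infty$-space on a space $W$, since then
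$$X\otimes N=\coprod_n(X\times W)^n_{h\Sigma_n}.$$
Every $E_\infty$-space is the realization of a simplicial object of free ones, and both $X\otimes-$ and the underlying space commute with realization. ∎

*(iii) The stable range*

**Proposition 4.6:** *Let $X$ be a connected finite complex and $\mathbb F$ a field, and stabilize at a base point of $X$. For $i<n/2$,*
$$H_i\big((X\otimes\mathcal F)_n,(X\otimes\mathcal F)_{n-1};\mathbb F\big)=0.$$
*If $\mathbb F$ has characteristic not $2$, then also $H_i((X\otimes\mathcal F)_n;\mathbb F^-)=0$ for $i<n/2$.*

**Proof:** Consider chain complexes with an additional grading by a weight $n\ge0$. Call such a complex *steep* if its homology in weight $n$ vanishes in degrees $i<n/2$. Steep complexes are closed under extensions, homotopy colimits and tensor products. All tensor products below are derived.

The twisted chains of $\mathcal F$ are steep by Corollary 4.3(iii). Orientation characters multiply under orthogonal sum, so the twisted chains of each $\mathcal F^{X_p}$ are steep. Realization gives the second assertion.

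For the first, let $D=C_*(\mathcal F;\mathbb F)$. This is a graded $E_\infty$-algebra with $D_0=\mathbb F$, and $X\otimes D=C_*(X\otimes\mathcal F;\mathbb F)$. Let $N$ be the cone of multiplication by $\sigma$ on $D$. It is a $D$-module with $N_0=\mathbb F$, and it is steep by Corollary 4.3(ii). Filter $N$ by its submodules of weight at least $j$. The quotients are the complexes $N_j$, on which $D$ acts through $\mathbb F$. The filtration is finite in each weight.

We first show that $B=\mathbb F\otimes_D\mathbb F$ is steep. The complex $\mathbb F\otimes_DN$ has one class in weight and degree zero, and one in weight and degree one, so it is steep. In weight $n$ there is a cofibre sequence
$$(\mathbb F\otimes_DN_{\ge1})_n\longrightarrow(\mathbb F\otimes_DN)_n\longrightarrow B_n.$$
The first term is filtered with quotients $B_{n-j}\otimes N_j$, $j\ge1$. The claim follows by induction on $n$.

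Now put $D_X=(X\otimes D)\otimes_D\mathbb F$. This construction takes homotopy pushouts of pointed spaces to relative tensor products. Since $D_{\rm pt}=\mathbb F$ and $D_{S^0}=D$, we have $D_{S^1}=B$. By the bar resolution, relative tensor products of steep algebras are steep. Every connected finite complex is obtained from $S^1$ and the point by iterated pointed homotopy pushouts, so $D_X$ is steep.

Finally, the cone of $\sigma$ on $X\otimes D$ is $(X\otimes D)\otimes_DN$. It is filtered with quotients $D_X\otimes N_j$, so it is steep. ∎

**Theorem 4.7:** *Each $\mathcal S_n$ is connected, and both vanishing statements of Proposition 4.6 hold with $\mathcal S$ in place of $X\otimes\mathcal F$. Moreover,*
$$\mathcal S^{gp}\simeq\mathbb{CP}^\infty_+\wedge ko,$$
*and the map $\mathcal S^{gp}\to\mathcal Q^{gp}$ is induced by collapsing $\mathbb{CP}^\infty$ to a point.*

**Proof:** The map $\mathcal F_n\to\mathcal S_n$ is the open set of generators in the vector bundle $L$. It is a smooth surjection, so $\mathcal S_n$ is connected and is the realization of its Čech nerve.

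A $p$-simplex of the nerve is a spin algebra with generators $\ell_0,\dots,\ell_p$. Set $T=\mathbb C^*$, and write
$$\varphi(a)=q(a\ell_0^2),\qquad u_i=\ell_i/\ell_{i-1}\in A^\times.$$
This identifies the $p$-simplices with $\mathcal F_n(T^p)$. The map $\sigma$ lifts to the nerve by adding the algebra $\mathbb C$ with all $\ell_i=1$. The vanishing statements now follow from Propositions 4.5 and 4.6 by realization.

Retaining only the quadratic space $L$ and the operators $u_i$ gives a map of simplicial $E_\infty$-spaces from the Čech nerve to $\mathcal Q(T^\bullet)$, where $T^\bullet$ is the nerve of the group $T$. For $\mathcal Q$, the maps $\alpha_{T^p}$ commute with the simplicial operators. So the realization of $\mathcal Q(T^\bullet)$ is $BT\otimes\mathcal Q$, and its group completion is $\mathbb{CP}^\infty_+\wedge ko$.

By the group completion theorem [MS], the identity component of $\Omega^\infty\mathcal F^{gp}$ has homology $\varinjlim H_*(\mathcal F_n)$. By Corollary 4.3(i), the map $\mathcal F^{gp}\to ko$ is a homology equivalence of infinite loop spaces, hence an equivalence. By Proposition 4.5, so is $\mathcal F(T^p)^{gp}\to\mathcal Q(T^p)^{gp}$ for every $p$. Realization completes the proof. ∎

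## §5. Homotopy Groups and Tautological Classes

*(i) The fundamental group and the double cover*

The identity component of $\Omega^\infty(\mathbb{CP}^\infty_+\wedge ko)$ is $BO\times Y$, and $Y$ is simply connected. Theorem 4.7 gives maps $\mathcal S_n\to BO\times Y$ whose first component classifies $(L,q)$. By the group completion theorem they induce an isomorphism $\varinjlim H_*(\mathcal S_n)\cong H_*(BO\times Y)$.

**Theorem 5.1:** *For $n\ge3$, the map $\mathcal S_n\to BO\times Y$ is $\lfloor n/2\rfloor$-connected.*

**Proof:** The fibre of $\mathcal F_n^0\to\mathcal S_n$ is the set of isotropic generators of $L$. This is open in the quadric cone with its vertex removed, so the map is smooth. For $n\ge3$ the cone is irreducible and spans $L$, while the non-generators form a finite union of proper subspaces. So the fibres are non-empty and connected.

By Lemma 2.2 and Proposition 4.1, $\pi_1(\mathcal S_n)$ is a quotient of $\pi_1(BO(n-2))=\mathbb Z/2$. It therefore maps isomorphically to $\pi_1(BO\times Y)$.

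The relative homology of the universal covers, with coefficients in a field $\mathbb F$, is $H_*(BO\times Y,\mathcal S_n;\mathbb F[\mathbb Z/2])$. The module $\mathbb F[\mathbb Z/2]$ is an extension of $\mathbb F$ by $\mathbb F$ in characteristic $2$, and is $\mathbb F\oplus\mathbb F^-$ otherwise.

With coefficients $\mathbb F$, the relative homology vanishes for $i<(n+1)/2$ by Theorem 4.7. In characteristic not $2$ one has $H_*(BO\times Y;\mathbb F^-)=0$, so the relative group with coefficients $\mathbb F^-$ is $H_{i-1}(\mathcal S_n;\mathbb F^-)$. This vanishes in the same range.

All the integral homology groups are finitely generated, so the relative integral homology of the universal covers vanishes for $i\le n/2$. The relative Hurewicz theorem finishes the proof. ∎

**Proof of Theorem A:** By Theorem 3.5 we may replace $\mathcal P_g$ by $\mathcal L_g$. Set $n=2g-2$. Then $\mathcal L_g$ is the bundle over $\mathcal S_n$ with fibre $O(n)/U(g-1)$ associated to $(L,q)$. Hence we have a map of homotopy pull-backs
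$$\mathcal L_g\simeq\mathcal S_n\times_{BO(n)}BU(g-1)\longrightarrow(BO\times Y)\times_{BO}BU\simeq BU\times Y.$$
It covers a $(g-1)$-connected map, by Theorem 5.1. On fibres it is $O(n)/U(g-1)\to O/U$, which is $(2g-3)$-connected. So it is $(g-1)$-connected. Its first component classifies $V$, which is the quotient of $\mathbb E_1$ by the trivial line spanned by $\eta$.

To compute $\pi_*Y$, filter $\mathbb{CP}^\infty$ by the spaces $\mathbb{CP}^{2a}$. The quotient $\mathbb{CP}^{2a+2}/\mathbb{CP}^{2a}$ has two cells joined by $Sq^2$, so it is stably $\Sigma^{4a}\mathbb{CP}^2$. Wood's theorem (see [Ma]) says that $ko\wedge\mathbb{CP}^2\simeq\Sigma^2ku$. Thus $ko\wedge\mathbb{CP}^\infty$ is filtered with quotients $\Sigma^{4a+2}ku$, $a\ge0$.

These quotients have free homotopy groups, concentrated in even degrees. So $\pi_{2j}Y=\mathbb Z^{\lfloor(j+1)/2\rfloor}$ and the odd groups vanish. Adding $\pi_*BU$ gives the stated groups. ∎

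*(ii) Chern characters*

For $j\ge1$, the classes $\mathrm{ch}_j(L^m)\in H^{2j}(\mathcal S_n;\mathbb Q)$ are additive under orthogonal sum and compatible with $\sigma$. So they come from primitive classes $P_j(m)\in H^{2j}(BO\times Y;\mathbb Q)$. For $j$ even, $P_j(1)$ is the usual generator from $BO$.

**Lemma 5.2:** *The classes $P_j(m)$ with $j\ge1$ and $2\le m\le\lfloor(j+3)/2\rfloor$ freely generate $H^*(BO\times Y;\mathbb Q)$ as an algebra over $H^*(BO;\mathbb Q)$.*

**Proof:** The rational cohomology of the infinite loop space $BO\times Y$ is freely generated by its primitives. These are dual to the rational homotopy groups, so they lie in even degrees and have dimension $\lfloor j/2\rfloor+1$ in degree $2j$. The listed classes, together with $P_j(1)$ for $j$ even, are exactly this many. It suffices to show that they are linearly independent.

Over $BO(2)\times B\mathbb C^*$, let $E$ be the universal quadratic space and $H$ the universal line, and put $x=c_1(H)$. Using the form on $E$ as multiplication, define
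$$A=\mathbb C\oplus(E\otimes H^{-1})\oplus H^{-2},\qquad L=A\otimes H=H\oplus E\oplus H^{-1}.$$
Let $q$ be the projection of $L^2=A\otimes H^2$ to its last summand. This is a family of spin algebras with $L^m=L\otimes H^{m-1}$. On it,
$$P_j(m)=\sum_{0\le 2a\le j}\mathrm{ch}_{2a}(L)\,\frac{x^{j-2a}}{(j-2a)!}\,(m-1)^{j-2a}.$$
The classes $\mathrm{ch}_{2a}(L)x^{j-2a}$ are linearly independent, because the $a$-th has degree exactly $a$ in the Pontryagin class of $E$. The matrix of the numbers $(m-1)^{j-2a}$, for our values of $m$, is a Vandermonde matrix in the $(m-1)^2$, up to non-zero row factors. It is therefore invertible. ∎

**Proof of Theorem B:** By Lemma 5.2, $H^*(BU\times Y;\mathbb Q)$ is freely generated by the Chern characters from $BU$ and the $P_j(m)$ with $2\le m\le\lfloor(j+3)/2\rfloor$. On $\mathcal P_g$ the former pull back to $\mathrm{ch}_j(\mathbb E_1)$. By (3.4), the latter pull back to $\mathrm{ch}_j(\mathbb E_m)-\mathrm{ch}_j(\mathbb E_{m-1})$. Now apply Theorem A. ∎

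## §6. Curves without a Differential

*(i) Base points*

A node is *separating* if normalizing it disconnects the curve. The following is due to Catanese [Ca]; we give a proof for convenience.

**Lemma 6.1:** *Let $C$ be a reduced Gorenstein curve of positive genus. The singular points of $C$ at which all sections of $\omega_C$ vanish are exactly the separating nodes. If there are none, then $\omega_C$ is globally generated.*

**Proof:** By duality, $x$ is a base point exactly when $\dim\mathrm{Hom}(\mathfrak m_x,\mathcal O_C)=2$.

At a singular point of any reduced curve one has $\mathcal Hom(\mathfrak m_x,\mathcal O)=\mathcal End(\mathfrak m_x)\supsetneq\mathcal O$. In the Gorenstein case the colength is one. So a singular point $x$ is a base point exactly when the partial normalization $\operatorname{Spec}\mathcal End(\mathfrak m_x)$ is disconnected. This holds at a separating node.

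Conversely, if it holds, then $C$ is the union of two curves $C_1,C_2$ meeting in the reduced point $x$. We then have $\mathfrak m_x=\mathfrak m_1\oplus\mathfrak m_2$ and $\mathcal End(\mathfrak m_i)=\mathcal O_{C_i}$. So both $C_i$ are smooth at $x$, and $x$ is a separating node.

If $x$ is a smooth base point, there is a non-constant $f\in H^0(\mathcal O(x))$. It maps the component $C_1$ through $x$ isomorphically to $\mathbb P^1$, and is constant on the other components. Since the genus is positive, there are other components. Let $C_2$ be a connected component of their union. As $f$ is constant on $C_2$, it meets $C_1$ in a single reduced point. By the criterion above, that point is a singular base point. ∎

*(ii) Connectivity*

**Proof of Theorem C(i):** Let $\mathcal G_g^\circ\subset\mathcal G_g$ be the open substack where $\omega_C$ is globally generated. Singular base points form a closed subset of the universal curve. So, by Lemma 6.1, the separating nodes of curves near $C$ lie near the separating nodes of $C$.

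The deformations of a reduced curve map smoothly to the product of the deformation spaces of its singular points [SP]. Hence, near $C$, an atlas of $\mathcal G_g$ is analytically a product $\Delta^r\times W$, in which $\mathcal G_g^\circ$ is $(\Delta-\{0\})^r\times W$. Here the discs $\Delta$ carry the smoothing parameters of the separating nodes. It follows that $\mathcal G_g^\circ$ is dense, and that connected coverings of components of $\mathcal G_g$ stay connected over it. So $\mathcal G^\circ_g\to\mathcal G_g$ is bijective on $\pi_0$ and onto on $\pi_1$.

Let $\mathcal P_g^s\subset\mathcal P_g$ be the open substack where the zero scheme $Z$ is reduced. Such a curve is smooth along $Z$, and $Z$ meets every component because $\omega_C$ is ample. So the curve is reduced, and by Lemma 6.1 it lies in $\mathcal G_g^\circ$. By Bertini's theorem, the fibres of $\mathcal P_g^s\to\mathcal G_g^\circ$ are non-empty Zariski open subsets of $H^0(\omega_C)$.

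Lemma 2.2, Theorem 3.5 and Example 3.6 now show that $\mathcal G_g$ is connected, and that $\pi_1(\mathcal G_g)$ is a quotient of $\pi_1(\mathcal P_g^s)=\Gamma$.

We kill $\Gamma$ by letting two zeros collide, as is done for the poles of rational maps in [BHM, §5]. Fix a smooth hyperelliptic curve $y^2=f(x)$, with $\deg f=2g+2$ and $f(0)=0$. Fix distinct $a_1,\dots,a_{g-2}$ which are not roots of $f$. As $t$ runs round a small circle about $0$, the differentials
$$\eta_t=(x-t)(x-a_1)\cdots(x-a_{g-2})\,\frac{dx}{y}$$
form a loop in $\mathcal P_g^s$ whose image in $\mathcal G_g$ is constant.

The loop exchanges the two zeros over $x=t$. It fixes the other zeros and the unit vectors of $L$ at them, since these extend over $t=0$. Its class in $\Gamma$ has determinant one, so it is a quarter turn in a coordinate plane.

Every such quarter turn is conjugate in $\Gamma$ to this one or to its inverse. The quarter turns generate $\Gamma$, since their images generate the symmetric group and their squares generate the even sign changes. Hence $\pi_1(\mathcal G_g)=1$. ∎

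**Proof of Theorem C(ii):** Let $\mathcal P_g^b\subset\mathcal P_g$ be the part lying over $\mathcal B_g$. It is the inverse image under $z$ of the open substack $\mathcal L_g^b$ where $V$ generates the $A$-module $L$.

The Lagrangian $V$ fails to generate exactly when it contains one of the lines $(\mathfrak mL)^\perp$, with $\mathfrak m$ a maximal ideal of $A$. The Lagrangians containing a given line form a subvariety which is empty or has codimension $g-2$. By Lemma 2.3, $H_i(\mathcal L_g,\mathcal L_g^b)=0$ for $i\le2g-5$.

For $g\ge5$, Theorems 3.5 and A therefore give $H_i(\mathcal P_g^b)\cong H_i(BU\times Y)$ for $i\le3$. By the Hurewicz theorem, these groups are $\mathbb Z,0,\mathbb Z^2,0$.

For $C$ in $\mathcal B_g$, the restriction of $\omega_C$ to a reduced component is ample and is generated by $H^0(C,\omega_C)$. So the differentials vanishing on that component have codimension at least two. Lemma 2.3, applied to $\mathcal P_g^b$ inside the vector bundle $\mathbb E_1$ over $\mathcal B_g$, shows that $H_i(\mathcal P_g^b)\to H_i(\mathcal B_g)$ is bijective for $i\le2$ and onto for $i=3$. ∎

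## Bibliography

[AHL] J. Alper, D. Halpern-Leistner, *The intrinsic approach to moduli theory*, arXiv:2603.21412.

[BHM] C.P. Boyer, J.C. Hurtubise, R.J. Milgram, *Stability theorems for spaces of rational curves*, Internat. J. Math. 12 (2001), 223–262.

[Bo1] S. Bozlee, *Connectedness of the moduli space of all reduced curves*, preprint, 2025.

[Bo2] S. Bozlee, *Close connectedness of the moduli stack of reduced curves*, arXiv:2604.03930.

[Ca] F. Catanese, *Pluricanonical Gorenstein curves*, in Enumerative Geometry and Classical Algebraic Geometry, Progr. Math. 24, Birkhäuser, 1982, 51–95.

[CY] D. Chen, F. Yu, *Gorenstein singularities with $\mathbb G_m$-action and moduli spaces of holomorphic differentials*, preprint, 2025.

[EP] D. Eisenbud, S. Popescu, *The projective geometry of the Gale transform*, J. Algebra 230 (2000), 127–173.

[GKR] S. Galatius, A. Kupers, O. Randal-Williams, *Cellular $E_k$-algebras*, arXiv:1805.07184.

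[GMP] D. Gori, L. Modin, M. Pernice, *Obstructions to the existence of good moduli spaces of $A_r$-stable curves*, arXiv:2607.12059.

[Har] J. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. 121 (1985), 215–249.

[Hat] A. Hattori, *Topology of $\mathbb C^n$ minus a finite number of affine hyperplanes in general position*, J. Fac. Sci. Univ. Tokyo 22 (1975), 205–219.

[HJNY] M. Hoyois, J. Jelisiejew, D. Nardin, M. Yakerson, *Hermitian K-theory via oriented Gorenstein algebras*, J. Reine Angew. Math. 793 (2022), 105–142.

[KM] A. Kupers, J. Miller, *$E_n$-cell attachments and a local-to-global principle for homological stability*, Math. Ann. 370 (2018), 209–269.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[Ma] A. Mathew, *The homology of tmf*, Homology Homotopy Appl. 18 (2016), 1–29.

[MS] D. McDuff, G. Segal, *Homology fibrations and the "group-completion" theorem*, Invent. Math. 31 (1976), 279–284.

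[Mu1] D. Mumford, *Pathologies IV*, Amer. J. Math. 97 (1975), 847–849.

[Mu2] D. Mumford, *Towards an enumerative geometry of the moduli space of curves*, in Arithmetic and Geometry II, Progr. Math. 36, Birkhäuser, 1983, 271–328.

[MW] I. Madsen, M. Weiss, *The stable moduli space of Riemann surfaces: Mumford's conjecture*, Ann. of Math. 165 (2007), 843–941.

[No] B. Noohi, *Homotopy types of topological stacks*, Adv. Math. 230 (2012), 2014–2047.

[Pi] H. Pinkham, *Deformations of algebraic varieties with $\mathbb G_m$ action*, Astérisque 20, 1974.

[Se1] G. Segal, *Categories and cohomology theories*, Topology 13 (1974), 293–312.

[Se2] G. Segal, *K-homology theory and algebraic K-theory*, in K-Theory and Operator Algebras, Lecture Notes in Math. 575, Springer, 1977, 113–127.

[SP] The Stacks Project, chapters *Moduli of Curves* and *Deformation Problems*.
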